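# The fundamental groups of strata of abelian differentials in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in genus g ≥ 4000 every non-hyperelliptic component of every projectivized stratum of abelian differentials lifts to simply connected submanifolds of Teichmüller space. Its orbifold fundamental group is therefore the framed mapping class group. There is no restriction on the orders of the zeros. In particular, the minimal strata are included.

## 1. Introduction

Let 𝓗 be a component of the stratum 𝓗(κ) of abelian differentials of genus g with n zeros, and let P𝓗 = 𝓗/ℂ\*. Kontsevich and Zorich classified these components [KZ2]. De Mourgues and Sportiello [DS] gave a combinatorial proof through Rauzy classes.

The next invariant is the fundamental group. Kontsevich and Zorich conjectured that strata are aspherical, with fundamental groups commensurable to some mapping class groups [KZ1]. The natural comparison is the monodromy

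μ: π₁^orb(P𝓗) → Mod_{g,n}.

The best previous results are as follows.

- For g ≥ 5 and 𝓗 non-hyperelliptic, the image of μ is the *framed mapping class group* Mod_{g,n}[ξ], the stabilizer of the homotopy class of the vertical vector field ξ. This group is finitely generated (Calderon–Salter [CS]).
- μ is injective if g ≥ d + max(r+4, 7), where r is the number of non-simple zeros and d is their total order (Salter [Sa]). This forces more than g of the zeros to be simple.
- μ is not injective for 𝓗^odd(4), 𝓗(3,1) and 𝓗^even(6), by work of Looijenga–Mondello, Wajnryb and Giannini (see [Sa, §1]).
- Asphericity fails for principal strata and many others (Chen–Huang–Qiu–Yu [CHQY]).

**Theorem.** *Let g ≥ 4000, let κ be any partition of 2g−2, and let 𝓗 be any non-hyperelliptic component of 𝓗(κ). Every component of the preimage of P𝓗 in the Teichmüller space 𝒯_{g,n} is simply connected. Equivalently, μ is injective. Hence*

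π₁^orb(P𝓗) ≅ Mod_{g,n}[ξ].

Some bound on g is necessary. We have not optimized ours.

**Corollary.** *Let g ≥ 4000.*

1. *The groups π₁^orb(P𝓗) are residually finite.*
2. *The framed mapping class groups of all these components are finitely presented.*
3. *The non-hyperelliptic component of P𝓗(2g−2) with the same spin parity as the hyperelliptic one is not aspherical.*

Non-asphericity of all non-hyperelliptic strata in large genus is announced in [CHQY] as work in progress.

**Method.** We cut differentials along vertical strips. Loops can be pushed into regions where the uncut part has bounded genus (§§2, 3, 5). Such a loop is null-homotopic if the part that was cut away is non-hyperelliptic (§4). The difficulty is to ensure this last condition. We do so in §6 by a Rauzy-type analysis of pairs of cyclic orders, whose exceptional cases are analogues of the classes Id and Id′ of [DS].

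Chambers, squares and pentagons are familiar from [BS, HKK, KQ]. Lemma 4.1 adapts an idea of Dolgachev–Libgober and Shimada that is also used in [Sa].

Throughout, a *covering* is a principal bundle with discrete group, so it is trivial if it has a section. *1-connected* means nonempty, connected and simply connected.

## 2. Strips, chambers and walls

### Types

Replace each pole of order b ≥ 2 of a meromorphic differential by its circle of directions. Upward vertical trajectories leave this circle at b−1 *sources* and arrive at b−1 *sinks*.

A *type* B consists of:

- a compact oriented surface S;
- a finite set Z of interior points with orders;
- sources and sinks on ∂S;
- a homotopy class, rel ∂S, of nowhere-zero vector field ξ on S∖Z, modelled on a vertical field near Z and ∂S.

Every component of S has boundary and meets Z. Orders are positive, except on the auxiliary surfaces A_σ below, where order 0 is allowed.

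Let T(B) be the space of differentials marked by B whose vertical field is homotopic to ξ. It is a complex manifold with period coordinates in H¹(S,Z;ℂ), of dimension N = |Z| − χ(S).

The group ℂ acts by ω ↦ eᵗω, with the marking following continuously. If S is connected and N > 0, the action is free. The quotient is the locus, in the Teichmüller space of the pointed closed surface, of curves carrying a differential with the given orders and with vertical field freely homotopic to ξ.

We also use *cylindrical types*. Here S is connected and there are exactly two poles, both simple. One whole boundary circle is the source and the other is the sink, and isotopies may rotate them. We require the vertical flow to leave the source and enter the sink.

An *arc* is an isotopy class of embedded arc in S∖Z from a source to a sink. It is *admissible* if its winding number relative to ξ is zero. A *system* σ is a set of disjoint admissible arcs, and it is *nonseparating* if S∖σ is connected. Cutting along a nonempty σ gives a non-cylindrical type B_σ, with N(B_σ) = N − |σ|.

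Left and right refer to the direction of the arcs. In a non-cylindrical type, two arcs with the same source and sink are *parallel* if they have the same left-to-right order at both ends. Two arcs with ends on one boundary circle *cross* if their ends interlace.

### Strips

The critical vertical trajectories cut X ∈ T(B) into half-planes, infinite strips of finite width, and invariant pieces of finite area [St, HKK]. The strips form a system D(X), which is nonempty if B is cylindrical.

The set V_σ = {X : σ ⊂ D(X)} is open. Replacing each strip of σ by two half-planes gives a surface X_σ ∈ T(B_σ). Conversely, the strips can be reinserted with any width and shear. Thus

V_σ ≅ T(B_σ) × (ℝ_{>0} × ℝ)^σ.  (1)

The strips of X_σ are the remaining strips of X.

If |σ| = N, then X_σ is a union of cones and V_σ is a cell, called a *chamber*. If |σ| = N−1, then T(B_σ) ≅ ℂ, and X_σ has just one saddle connection. The locus in V_σ where it is vertical is a union of real hypersurfaces, called *walls*. Rotating X_σ by ±π passes from one chamber to the next.

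**Lemma 2.1.** *In each component of T(B), the union of the chambers and walls is nonempty, connected and π₁-surjective.*

*Proof.* First let B be non-cylindrical. The *extent* of a boundary line of a strip or half-plane is the distance between its lowest and highest zeros.

At a sink, the upward rays issuing from zeros lie side by side, separated by strips. Let y₀,…,y_r be their starting heights in a common chart. The horizontal half-plane at this sink is {y > max yᵢ}. The same holds at a source, with min in place of max. Looking at horizontal rays far out in each vertical half-plane gives two facts.

(i) X has no horizontal strip if and only if the boundary of each vertical half-plane has extent 0, y₀ = y_r = max yᵢ at each sink, and y₀ = y_r = min yᵢ at each source.

(ii) If X has no vertical strip, the extent of the boundary of a vertical half-plane is the total width of the ends of horizontal strips in it.

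In particular, a surface with strips of neither kind is a union of cones and has N = 0.

Let F(B) be the closed set of surfaces with no horizontal strip. We claim that, for every local system M,

Hⁱ_c(F(B); M) = 0 for i > N.  (2)

For X₀ ∈ F(B), define inductively σ_j = D(X_{j−1}), and let X_j be (X_{j−1})_{σ_j} rotated by π/2. Each X_j has no horizontal strip. The process ends after N strips in total.

Stratify F(B) by the sequence (σ₁, σ₂, …). Since the sets V_σ are open, the lexicographic order on (|σ₁|, |σ₂|, …) gives a finite filtration by closed sets. Its successive differences are topological disjoint unions of strata. So it suffices to prove (2) for one stratum.

A stratum has as coordinates the widths w_j and shears s_j of the strips σ_j. Here the shear of a strip is the height difference between the highest zeros on its two sides.

By (i), the stratum is defined by affine equations and weak inequalities in each s_j. By (ii), their constant terms depend only on w_{j+1}. The inequalities yᵢ ≤ y₀ bound all partial sums of the shears at a sink from above. Hence each fibre of the width map to ℝ^N is a closed convex set containing no line.

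Such a set has no compactly supported cohomology in positive degrees. The Leray spectral sequence now gives (2).

For any type B, let Y = {X : |D(X)| ≤ N−2}. By (1) and a rotation, the locus D(X) = σ is homeomorphic to F(B_σ) × ℝ^{2|σ|}. Its compactly supported cohomology vanishes above degree N + |σ|. Thus Hⁱ_c(Y; M) = 0 for i > 2N−2.

Poincaré duality gives H_i(T(B), T(B)∖Y; M) = 0 for i = 0, 1. Take M to be the group ring of the fundamental group of a component. ∎

### Sectors and hyperellipticity

In a chamber, each boundary line contains exactly one zero. The vertical directions divide a zero of order k into 2k+2 *sectors* of angle π, facing alternately left and right. A strip occupies two sectors and a half-plane occupies one. Let ρ send each sector to the next one counterclockwise.

A *half-turn* on a set H of one or two zeros is an involution ι of their sectors that commutes with ρ, exchanges left and right, and is transitive on H. A strip is *ι-symmetric* if ι exchanges its two sectors. One symmetric strip determines H and ι.

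Let B be connected, of genus at least 2. *A chamber lies in a hyperelliptic component if and only if all its strips are symmetric for a single half-turn.*

Indeed, the saddle connections crossing the strips form a basis of H₁(S,Z). On a hyperelliptic component the involution acts as −1 on period coordinates, so it preserves each strip. Conversely, such a half-turn extends to an involution of every surface in the chamber. It acts as −1 on homology, so its quotient has genus 0.

We record three consequences.

- Cutting some but not all strips of a hyperelliptic chamber leaves a connected surface with all strips symmetric.
- A hyperelliptic chamber has no two parallel strips.
- A non-hyperelliptic chamber has an *obstruction*: a set O of at most two strips such that X_σ is non-hyperelliptic for every nonseparating σ disjoint from O. If |Z| ≥ 3, take O = ∅.

Write T°(B) for the union of the non-hyperelliptic components. For nonseparating σ, let V°_σ ⊂ V_σ correspond to T°(B_σ). These sets decrease as σ grows.

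**Fact 2.2.** *Let B be connected, of genus at least 3. Then T°(B) is nonempty, and all its components map onto the same component of the unmarked stratum. A stratum has at most one hyperelliptic component.*

By Boissy [Bo, Theorem 1.2], a meromorphic stratum of genus at least 3 has one non-hyperelliptic component for each spin parity when parity is defined, and one otherwise. Parity is determined by ξ. By Kawazumi [Ka], the orders and, when defined, the parity determine ξ up to diffeomorphism and free homotopy. This gives nonemptiness. For a cylindrical type, nonemptiness follows by cutting one admissible arc (Lemma 3.2).

## 3. Complexes of admissible arcs

**Lemma 3.1.** *Let K be a 1-connected simplicial complex. To each simplex Δ of dimension at most 2 attach a nonempty subspace U_Δ of a space M, decreasing in Δ and connected when dim Δ ≤ 1. Suppose a covering of M is trivial over U_v for each vertex v. Then it has sections s_v over U_v such that s_v = s_{v′} on U_{vv′} for each edge vv′.*

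*Proof.* The sets of sections over the U_v form a local system on K, which must be constant. ∎

The next two lemmas use only winding numbers. They apply to any connected surface with a vector field and with sources and sinks on its boundary. The *pattern* of a system consists of its endpoints and the left-to-right orders at them.

**Lemma 3.2.** *If a pattern is realized by disjoint arcs with connected complement of genus at least 2, then it is so realized by admissible arcs.*

*Proof.* By the Euclidean algorithm, every one-holed torus contains a nonseparating curve of winding number 0. Band-summing such curves from two disjoint tori gives a nonseparating curve of winding number ±1. Twisting a dual curve about it produces nonseparating curves of every winding number.

Now correct the arcs one at a time, by band-summing each with a suitable nonseparating curve in the complement of the system. ∎

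We need five complexes. In each, the vertices are nonseparating systems of the stated kind. A simplex is a set of disjoint vertices whose union is nonseparating.

(a) Single arcs joining different poles, when B has at least two poles.

(b) Parallel pairs.

(c) Crossing pairs, when B has one pole.

(d) *Witnesses*, when B is cylindrical. A witness is a system of five arcs whose complement has one boundary circle, and whose left-to-right cyclic orders at the source and the sink are not opposite. An example has orders (12345) and (13254).

(e) Single arcs, on a surface with one boundary circle, one source and one sink. Here we also require the arcs of a simplex to cross pairwise.

**Lemma 3.3.** *In genus γ ≥ 100 these complexes are 1-connected.*

*Proof.* We use two theorems.

- The complex of nonseparating systems of arbitrary arcs between two distinct boundary points is (2γ−2)-connected (Harer; see [Wa, Theorem 4.8]).
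- The complex of disjoint one-holed genus h subsurfaces tethered to a boundary interval is (γ−2h−1)/(h+1)-connected [Pu, Theorem D].

For (d), first fix a point on each boundary circle and require all arcs to end at these points. In every case, some allowed pattern π has all its arcs running from one source s to one sink t.

*Step 1: coloured arcs* (compare [HV]). Choose six boundary points sᵢ, tᵢ, i = 1,2,3, on a surface of genus at least 10. Give colour i to arbitrary arcs from sᵢ to tᵢ. Let R⁺ be the complex of nonseparating sets of disjoint coloured arcs. Let R ⊂ R⁺ consist of the simplices with no repeated colour.

The link of each edge of R⁺ contains a vertex of colour 1. The colour 1 part of the link of each vertex is connected. So paths and loops can be pushed into colour 1, and R⁺ is 1-connected.

The same argument works with two colours. Replacing each monochromatic edge by a detour through the other colour shows that the two-colour version of R is connected. The same holds for R.

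Now fill a loop in R by a disc in R⁺. Subdivide each monochromatic triangle using a vertex of another colour. The link in the disc of a monochromatic edge then consists of two vertices of the other colours. Join them by a path in the two-colour complex of the complement of that edge, and replace the star of the edge accordingly. This removes all monochromatic edges, so R is 1-connected.

*Step 2.* Let K be one of our complexes. Let Σ be a genus 21 subsurface tethered just to the left of s. Let K(Σ) ⊂ K be the image of the corresponding complex for the complement of Σ and its tether. We claim that, for γ ≥ 50, any two vertices of K(Σ) are connected in K, and every loop in K(Σ) is null in K.

Split Σ into three subsurfaces Σᵢ of genus 7. Delete a neighbourhood of Σ, its tether, and the boundary interval from the tether to s. Inside the deleted region choose disjoint bands running from s through Σᵢ to boundary points sᵢ of what remains. Choose points tᵢ just to the right of t, in the opposite order.

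An arc a of colour i, together with its band and Σᵢ, determines a subsurface of genus 7 joining s to t. By Lemma 3.2 this subsurface contains a nonseparating admissible system v(a) of pattern π.

The map a ↦ v(a) is a simplicial map R → K. If a coloured simplex is nonseparating in the complement of a simplex Δ of K(Σ), then its image lies in the link of Δ. In case (e), our choice of sides and orders gives the required crossings.

Apply Step 1 in the complements of the vertices and edges of K(Σ). It lets us push vertices and loops of K(Σ) to vertices and loops coming from R. This proves the claim.

*Step 3.* Let P be the complex of tethered genus 21 subsurfaces. It is connected for γ ≥ 43 and 1-connected for γ ≥ 65.

Every vertex and edge of K lies in some K(Σ), and adjacent subsurfaces have a common vertex of K in their complement. So Step 2 shows that K is connected for γ ≥ 50.

For γ ≥ 100, it follows that the subcomplexes attached to vertices and edges of P are connected. Those attached to triangles are nonempty. Lemma 3.1 gives compatible sections of the universal cover of K over the K(Σ).

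At a vertex v these sections all agree, because the complex of tethered subsurfaces in the complement of v is connected. So the universal cover has a section over the 1-skeleton, and K is 1-connected.

*Step 4: free ends in (d).* Two lifts of a witness to arcs with fixed ends differ by a sequence of moves, each carrying an outermost end once around a boundary circle. Two lifts differing by one move can be made disjoint. They have a common neighbour by Lemma 3.2.

So every edge loop in (d) lifts to a loop after inserting backtracks. Hence (d) is 1-connected. ∎

## 4. Killing loops

**Lemma 4.1.** *If B is connected, of genus γ ≥ 2, and has d ≥ 2γ+5 double poles, then T(B) is 1-connected.*

*Proof.* Let E be the Teichmüller space of the closed surface S̄ marked with all zeros and poles. Let E′ be the same with the double poles forgotten.

Each point of E carries a flat metric, unique up to scale, with singularities of the prescribed orders. Comparing its connection with ξ gives a class h ∈ H¹(S̄;ℝ), and T(B)/ℂ = {h = 0}.

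A fibre of E → E′ is the universal cover of the space of reduced degree d divisors avoiding the other marked points. Moving the divisor from D to D′ multiplies the metric by exp(2 Re∫θ), where θ has residue divisor D−D′ and imaginary periods. By Riemann's bilinear relations, h is therefore, on each fibre, the lifted Abel–Jacobi map followed by a real affine isomorphism.

Put W = E′ × H¹(S̄;ℝ). The map E → W factors as a universal covering E → E₀ followed by a submersion f: E₀ → W. Here E₀ lies in a bundle of complete linear systems |L_b|, b ∈ W. It is the complement of the hypersurfaces Δ_b of divisors that are non-reduced or meet a marked point.

Every divisor of degree at most 6 imposes independent conditions on L_b. So, off a closed set of codimension at least 3 in each fibre, the family Δ_b is locally trivial. Its transverse singularities are nodes, cusps and tacnodes.

Choose a plane in |L_b| that avoids this closed set and is transverse to the remaining strata. These conditions are open, so the plane extends over a small ball U ⊂ W. The complements of Δ in these planes form a fibre bundle. By Zariski's theorem [Ch], a plane transverse to a Whitney stratification of Δ_b induces an isomorphism on π₁ of the complements.

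Thus the fibres of f are connected and their fundamental groups are locally constant. Their universal covers, based along a section, assemble into a covering of f⁻¹(U). Hence each fibre over U includes into f⁻¹(U) by an isomorphism on π₁.

Coverings of the fibres therefore form a locally constant stack on W, which is constant because W is contractible. So a fibre includes into E₀ by an isomorphism on π₁. The same argument applies over E′ × {0}.

It follows that f⁻¹(E′ × {0}) is connected and includes into E₀ by an isomorphism on π₁. Its preimage {h = 0} in E is therefore 1-connected. ∎

For a system σ, define the *outer surface* A_σ as follows. Replace B_σ by one cone for each of its boundary circles, and reinsert the strips σ. The result is a chamber with the same poles as B and with strips σ. It has one zero for each pole of B_σ.

**Lemma 4.2.** *Let B be connected, possibly cylindrical. Suppose B_σ has one pole and genus γ′, that B has genus at least 3γ′+15, and that A_σ is non-hyperelliptic. Then the inclusion V_σ → T(B) is homotopic to a map into a 1-connected subset.*

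*Proof.* The surface A_σ has one zero and genus a ≥ 2γ′+15.

Let α ∈ σ. Rotate the factor T(B_{σ∖α}) of V_{σ∖α} through angles from 0 to ±π. This deforms V_σ onto V_{σ′}, where σ′ is obtained by sliding both ends of α to the next marked points of B_{σ∖α} and reversing α.

The surface underlying B_{σ′} is homeomorphic to that of B_σ. Performing the same rotation on the outer surface shows that A_{σ′} is the chamber adjacent to A_σ across the corresponding wall. So every wall crossing of the outer surface is realized by a homotopy of this kind.

By Lemma 3.2, the type of A_σ has a nonseparating system τ of mutually parallel arcs whose complement has genus 3. That complement has at least a−4 double poles, one between each two consecutive arcs.

By Fact 2.2, the component of A_σ contains a chamber having such a system among its strips. By Lemma 2.1, this chamber is reached by finitely many wall crossings.

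So we may assume that τ ⊂ σ. Then B_τ has genus γ′+3 and at least a−4 ≥ 2(γ′+3)+5 double poles. By Lemma 4.1, the set V_τ ⊃ V_σ is 1-connected. ∎

## 5. Connectedness and descent

**Proposition 5.1.** *If B is connected, non-cylindrical and of genus at least 315, then T°(B) is connected.*

*Proof.* Call a nonseparating system σ *coherent* if V_σ lies in one component of T(B).

Suppose B_σ has genus at least 100. Use complex (a) if B_σ has several poles, and complex (c) if it has one. Every component of T(B_σ) contains a chamber, and the strips of that chamber include a vertex v of the complex. In (a) this holds because the surface is connected. In (c) it holds because the strips span the symplectic space H₁(S,∂S;𝔽₂) of the cut surface.

Adjacent vertices have intersecting sets V_v by Fact 2.2, and the complex is connected. So σ is coherent if every σ∪v is.

Start with a nonseparating parallel pair and iterate. This reduces its coherence to that of systems σ containing it for which B_σ has one pole and genus 100. For these, A_σ has parallel strips, so it is non-hyperelliptic and Lemma 4.2 applies. Thus every nonseparating parallel pair is coherent.

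Since complex (b) is connected, all these pairs give the same component. By Lemma 3.2 and Fact 2.2, every component of T°(B) contains a surface with such a pair of strips. ∎

**Proposition 5.2.** *Let B have one pole and genus γ ≥ 320. A covering of T°(B) that is trivial over V°_P for every crossing pair P is trivial.*

*Proof.* By Proposition 5.1 and Lemmas 3.1 and 3.3, there are sections s_P over V°_P that agree on V°_{P∪P′} whenever P∪P′ is a nonseparating system of four arcs.

Fix a chamber D in T°(B). Its strips span the 2γ-dimensional symplectic space H₁(S,∂S;𝔽₂). A set of strips is nonseparating exactly when it is linearly independent.

Given any nine strips, there is a crossing pair in D that is independent modulo their span. Indeed, we can choose 2γ−9 > γ strips that are independent modulo that span, and they cannot span an isotropic subspace.

Call a crossing pair P ⊂ D *main* if the chamber lies in V°_P. A pair avoiding an obstruction is main, so main pairs exist.

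Let P and P′ be main, with obstructions O and O′ for X_P and X_{P′}. Choose a crossing pair P″ independent modulo P∪P′∪O∪O′. The chamber lies in V°_{P∪P″} and in V°_{P′∪P″}. So s_P = s_{P′} on it.

Each chamber thus has a well-defined section. A wall of D loses only one strip, and some main pair avoids that strip. So the sections extend across walls. Apply Lemma 2.1. ∎

## 6. Two simple poles

**Proposition 6.1.** *If B is cylindrical, of genus at least 3999, then T°(B) is 1-connected.*

Fix a covering of T°(B). We construct a section on each chamber and show that these sections extend across all walls.

### 6.1 Sections from witnesses

Let w be a witness. Add crossing pairs to w until the cut surface has genus 320. The resulting outer surface is non-hyperelliptic, because a hyperelliptic chamber has opposite cyclic orders at its two poles. By Lemma 4.2 and repeated use of Proposition 5.2, the covering is trivial over V°_w.

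By Lemmas 3.1 and 3.3(d), choose sections s_w over V°_w that agree on V°_{w∪w′} for each edge ww′. Call w *main* at X if X ∈ V°_w.

**Lemma 6.2.** *Let w and w′ be witnesses in a chamber containing X. Suppose X_{w∪w′} has a non-hyperelliptic component of genus at least 315. Then both witnesses are main, and s_w = s_{w′} at X.*

*Proof.* Both are main, because cutting a hyperelliptic chamber cannot produce such a component. By Lemma 3.2, choose a witness w₀ that is nonseparating in that component.

By Proposition 5.1, we can deform this component until w₀ consists of strips and has non-hyperelliptic complement. The deformation stays in V°_w ∩ V°_{w′}. At its end s_w = s_{w₀} = s_{w′}. ∎

### 6.2 Exceptional systems

A system σ has cyclic orders at the source and at the sink. Write α⁻ and α⁺ for the right neighbours of α in these two orders. Write L_α and R_α for the sectors on the left and right boundaries of α. The outer surface A_σ is described by

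ρR_α = L_{α⁻},  ρ⁻¹R_α = L_{α⁺}.

It has a zero of order 0 exactly when α⁻ = α⁺ for some α. We then call α and α⁻ *twins*.

Removing a strip δ from σ *contracts* it in A_σ. Its sectors u and v disappear, ρ⁻¹u is now followed by ρv, and ρ⁻¹v is followed by ρu.

Call σ *reversed* if its two cyclic orders are opposite. This is equivalent to all strips of A_σ being symmetric for one half-turn.

Call σ *exceptional* if it becomes reversed after merging twins. Equivalently, σ consists of blocks, each consecutive and in the same order at both poles, and the blocks have opposite cyclic orders at the two poles. Chambers of T°(B) are not exceptional. Forgetting the zeros of order 0 shows:

**(E)** If σ is exceptional, all zeros of A_σ of positive order have the same order. A strip with both sectors at one such zero occupies opposite sectors.

**Lemma 6.3.** *A non-exceptional system contains a witness.*

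*Proof.* Cut both cyclic orders at one arc α, and consider the crossing graph of the remaining arcs.

Suppose it contains, as an induced subgraph, two disjoint edges, a path on four vertices, or a triangle with a pendant edge. Each of these has nonsingular adjacency matrix mod 2, so the complement of those four arcs and α has one boundary circle. None of the three graphs is complete. So these five arcs form a witness.

Otherwise the graph has at most one nontrivial component. That component contains no induced edge plus isolated vertex, so it is complete multipartite. The permutation then consists of initial and final fixed points, with increasing runs in decreasing order between them. Hence σ is exceptional. ∎

**Lemma 6.4.** *Suppose at least 100 strips of A_σ are symmetric for a half-turn on H. If δ ∈ σ has a sector at H and is not symmetric, then σ∖δ is not exceptional.*

*Proof.* We check that (E) fails after contracting δ.

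*Suppose H is one zero.* If δ joins it to a zero of positive order, the symmetric strips gain sectors on one side only.

If δ is a loop, contraction gives two zeros of different orders. So (E) requires one of them to have order 0. But then the symmetric strips that avoid this zero lose four sectors on one side only.

*Suppose H consists of two zeros of order k.* If δ leaves H, or is a loop, contraction produces a zero of positive order different from k, while one zero of order k remains.

If δ joins the two zeros, number the sectors at each of them starting from δ. A strip joining them becomes opposite after contraction exactly when its two numbers agree. The symmetric strips do not have this property, since δ is not symmetric. ∎

We apply this lemma only when all zeros of A_σ have positive order, as its proof requires.

**Lemma 6.5.** *Every chamber of T°(B), and every wall whose system of strips is non-exceptional, has a main witness.*

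*Proof.* Let D be the chamber, or a chamber adjacent to the wall. Let σ = D or σ = D∖ε be the system in question. Take a witness w ⊂ σ, and suppose it is not main.

Then all strips of D∖w are symmetric for a half-turn ι on Z, and some δ ∈ w is not. In the wall case ε is symmetric, so ι remains a half-turn after contracting ε.

By Lemmas 6.4 and 6.3, σ∖δ contains a witness. Cutting along it leaves δ together with many ι-symmetric strips, so it is main. ∎

Since each V°_w is connected and the witness complex is connected, T°(B) is connected.

### 6.3 Squares and pentagons

Suppose X₀ has N−2 strips, no piece of finite area, and two vertical saddle connections a and b. Each of their four sides lies on a boundary line of a strip. We name such a line by the corresponding sector of the outer surface.

Near X₀ the strips persist. So any vertical saddle connection lies in a thin neighbourhood of a∪b. A new one can appear only at a corner of a∪b of angle π. We use two configurations.

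**Square.** The four sides lie on distinct lines. Then a and b open independently into thin strips. Four chambers and four walls surround X₀.

**Pentagon.** The connections a and b are consecutive on one line s₀, and their other sides lie on distinct lines s_a and s_b. When the angle on s₀ drops below π, a triangle with third side a+b appears. Five chambers and five walls surround X₀.

On one wall of the pentagon, a+b is vertical. On each of the other four, one of a and b is vertical and the other has opened into a thin strip. If b has opened, this thin strip is cut out of the strips bordering b. It runs along s₀ at one pole and along s_b at the other.

In either configuration, sections that agree across all but one of the walls also agree across the last one.

### 6.4 Each chamber has one section

**Lemma 6.6.** *Two main witnesses w and w′ in a chamber D give the same section.*

*Proof.* Call a chamber *special* if it has an involution of all its sectors that commutes with ρ, exchanges left and right, exchanges two strips, and preserves every other strip.

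Suppose s_w ≠ s_{w′}. We first show that D is special, and then derive a contradiction.

*Step 1: normalization.* Put τ = w∪w′. Some component C of X_τ has genus at least 350. By Lemma 6.2, C is hyperelliptic. Let ι be its half-turn and H its set of zeros.

At most 20 sectors of C belong to half-planes. There is a hyperelliptic chamber in the same stratum in which any two such sectors are separated by at least three sectors of strips: place the symmetric pairs of half-planes far apart.

By the uniqueness of the hyperelliptic component, we can deform C to such a chamber. This replaces D by a chamber D\* in the same component of V_τ. On D\* we still have s_w ≠ s_{w′}.

Call a strip of D\* a *defect* if it has a sector at H and is not ι-symmetric. By Lemma 6.2, any two witnesses avoiding the same defect are main and give the same section.

Since w and w′ are main, they avoid defects δ and δ′ respectively. If H ≠ Z, choose both defects to *leave* H, meaning that exactly one of their sectors is at H. This is possible because witnesses are nonseparating.

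No witness avoids both δ and δ′. So δ ≠ δ′, and D\*∖{δ,δ′} is exceptional by Lemma 6.3.

*Step 2: the chamber is special.* Let u, v be the sectors of δ, and u′, v′ those of δ′, with u and u′ at H.

Contract δ and δ′. Each new zero contains at least three sectors of strips of C, so no zero has order 0. Hence D\*∖{δ,δ′} is reversed. Its half-turn ι′ agrees with ι on the sectors of strips of C.

We claim that ιu ∈ {u,v,u′,v′}. Otherwise ρ⁻¹ιu, ιu, ριu remain consecutive after contraction. Applying ι′, we find that ρ⁻¹u and ρu are separated by a single sector, which does not belong to a strip of C.

If v is at H, or is adjacent to v′, then a sector of a strip of C follows ρ⁻¹u or precedes ρu after contraction. This is a contradiction. In the remaining case ρv = ρ⁻¹v, so v lies at a zero of order 0. This too is impossible, and the claim follows.

Suppose H = Z. The claim applies to all four sectors, so ι exchanges δ and δ′. It agrees with ι′ on all other sectors, so it preserves every other strip. The invariant part of H₁(S,Z;ℚ) then has rank 1. But this is the homology of a surface with one boundary circle relative to one point, which has even rank.

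So H ≠ Z, both defects leave H, and ιu = u′. If ρv = v′, applying ι′ gives ρv′ = v, again producing a zero of order 0. So v and v′ are not adjacent. It follows that ι′(ρ^{±1}v) = ρ^{±1}v′.

Thus ι′ extends by u ↔ u′ and v ↔ v′, and D\* is special. The involution persists as C is deformed back within its hyperelliptic component. So D is special.

We have proved the lemma for all non-special chambers.

*Step 3: a square.* In D\*, shrink δ and δ′ to width zero. Arrange that the right zero of δ ends above its left zero, and that the right zero of δ′ ends below its left zero.

The sides of the two resulting vertical saddle connections lie on

ρu, ρv, ρ⁻¹u′, ρ⁻¹v′.

These are four distinct sectors of other strips. For u and u′ this follows from Step 1. The sectors v and v′ are not adjacent and face opposite ways, which gives the remaining cases. So we have a square.

In each of the other three chambers of this square, at least three strips leave H. Two come from the vertical saddle connections. In addition, crossing either wall moves one end of a strip of C, at ρu or at ρ⁻¹u′, to a zero outside H.

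Hundreds of strips remain ι-symmetric. An involution making one of these chambers special would therefore equal ι at H. It could not preserve any strip leaving H. So these three chambers are not special, and each has a single section.

Each of the four walls is obtained by removing a strip that leaves H. So it is non-exceptional by Lemma 6.4, and it has a main witness by Lemma 6.5. On the two walls of D\* we may use w and w′. Going around the square gives s_w = s_{w′}, a contradiction. ∎

Each chamber now has a well-defined section. By Lemma 6.5, these sections extend across every non-exceptional wall.

### 6.5 Exceptional walls

Consider a wall with exceptional system σ and vertical saddle connection e. Let the left and right sides of e lie on R_α and L_β.

Since B has no zero of order 0, every zero of order 0 of A_σ contains R_α or L_β. For the same reason, these two sectors are not adjacent. In particular, σ has at most two pairs of twins, so it has many blocks.

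Call a wall *simple* if the two sides of its vertical saddle connection lie on different strips.

Suppose first that α ≠ β. Shrink α to width zero so that the zero on its left boundary hits the middle of e. This splits e into a and b, consecutive on s₀ = L_β. Their other sides lie on R_{α₁} and R_{α₂}, where α₁ and α₂ are the two left neighbours of α.

We have α₁ ≠ α₂. Otherwise L_α would lie at a zero of order 0 carrying no side of e. So we obtain a pentagon in which our wall is the wall a+b.

*Case 1: the wall is simple and σ has twins.* By left–right symmetry, assume L_β lies at a zero of order 0. Let β′ be the left twin of β. Then β′ is none of α, α₁, α₂.

On each of the other four walls, the thin strip lies between β′ and β at exactly one pole. This is impossible in an exceptional system with more than two blocks. Indeed, β′ and β would belong to one block, and the thin strip would then lie between them at both poles.

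So the other four walls are non-exceptional, and the sections extend across ours.

*Case 2: the wall is simple and σ is reversed.* Number the strips cyclically, with α = 0 and β = j. Then j ≠ 0, ±1, and {α₁,α₂} = {1,−1}.

On each of the other four walls, the vertical saddle connection has its left side on strip 1 or −1. Its right side is on strip j or on the thin strip. So these walls are simple.

The thin strip lies immediately to the right of strip ±1 at one pole, and immediately to the left of strip j at the other. Since j ≠ ±1, the system is not reversed.

Each of the four walls is therefore non-exceptional or covered by Case 1.

*Case 3: α = β.* If σ were reversed, the adjacent chambers would be reversed, hence hyperelliptic. So, by symmetry, we may assume that α has a right twin α′.

Shrink α′ to width zero with its right zero above its left zero. We obtain a vertical saddle connection f, consecutive with e on R_α. The other sides of e and f lie on L_α and L_{α″}, where α″ = (α′)⁻ ≠ α. This is a pentagon containing our wall.

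Its other four walls are simple:

- On the second wall where e is vertical, the thin strip separates the left side of e from α.
- On the two walls where f is vertical, its right side is on α″, and its left side is on α or on the thin strip.
- On the wall where e+f is vertical, its left side is on α and its right side is on the thin strip.

By the previous cases, the sections extend across these four walls, and hence across ours.

The covering now has a section over all chambers and walls. Lemma 2.1 completes the proof of Proposition 6.1. ∎

## 7. Closed surfaces

Let S be closed, of genus g ≥ 4000, with zeros Z and vector field ξ. Let T° be the space of marked holomorphic differentials with vertical field homotopic to ξ that lie in non-hyperelliptic components. Fix a covering of T°/ℂ\*. We show that it has a section.

An oriented curve in S∖Z is *upward* for ω if Im ω is positive on its tangent vectors. An upward simple closed curve is nonseparating and has winding number zero.

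For an oriented simple closed curve c with these two topological properties, define open sets

V_c = {ω ∈ T° : c is isotopic to an upward simple curve},

U_c = {ω ∈ V_c : c is the core of a cylinder}.

**Lemma 7.1.** *V_c is 1-connected. If c and d meet once, then V_c ∩ V_d is nonempty and connected.*

*Proof.* Replace the cylinder by two half-infinite cylinders. After rotation, this gives a surface of a cylindrical type B_c of genus g−1. It lies in a hyperelliptic component exactly when the closed surface does. The gluing parameter and the period of c each range over a half-plane. So U_c is 1-connected by Proposition 6.1.

On V_c, let Φᶜ_t insert a horizontal band of width t ≥ 0 along an upward representative of c. This adds a real multiple of the dual class of c to the periods. So it is a well-defined continuous semiflow.

It does not change Im ω, so it preserves membership in every V_d. It carries each compact subset of V_c into U_c for large t. Hence V_c is 1-connected.

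For the second assertion, name the curves so that d crosses c from right to left. Let W ⊂ U_c be defined by three conditions:

- Re ∫_c ω > 0;
- the arc d∖c is a vertical strip of the cut surface;
- Im ∫_d ω exceeds the length of that strip outside the cylinder.

Then W ⊂ V_d, since d is represented by a vertical segment followed by an upward segment across the cylinder.

The set W fibres, with nonempty convex fibres, over the part of V°_{d∖c} ⊂ T°(B_c) where Im ∫_c ω > 0. The set V°_{d∖c} is connected by Proposition 5.1. Vertical shears act on it and change Im ∫_c ω freely. So W is nonempty and connected.

Now let ω ∈ V_c ∩ V_d. The two sides of a bigon between upward curves run in the same direction, so the bigon can be removed keeping both curves upward. We may therefore take upward representatives meeting once.

Apply Φᵈ_t with t large, and then Φᶜ_s with s large enough to reach U_c. After the first step, c develops into a periodic staircase, with long horizontal steps and risers of bounded size. In particular, Re ∫_c ω > 0.

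The cut surface is obtained by attaching to the two banks of c the regions below and above this staircase, modulo its period. A vertical line through the middle of the band along d continues to infinity in both regions. So d∖c is a strip.

Finally, stretch the cylinder vertically. This stays in V_c ∩ V_d and eventually reaches W. ∎

**Proof of the Theorem.** Choose p ∈ S∖Z and remove a small disc around it. Place a source at the top of the disc and a sink at the bottom. Each vertex α of complex (e) closes up to an oriented curve c(α) through p.

To each simplex attach the intersection of the corresponding sets V_{c(α)}. For vertices and edges, Lemma 7.1 applies.

For a triangle, let c be the curve that leaves p furthest to the right. The other two curves give a nonseparating system σ in B_c. Take a surface in V°_σ with Im ∫_c ω > 0, and glue in a tall cylinder. All three curves are then upward, so the intersection is nonempty.

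Lemma 3.1 gives sections s_α of the pulled-back covering over V_{c(α)}, agreeing along edges.

Let Tᵖ be the space of differentials in T° for which ξ(p) points vertically upward, taken up to isotopies fixing p and ξ(p). The map Tᵖ → T°/ℂ\* is a fibration with connected fibres. So it suffices to construct a section over Tᵖ.

Every point of Tᵖ has an upward simple loop at p. To find one, follow a generic upward direction until it first returns to a short horizontal segment through p, and close up.

It remains to show that s_α = s_β at ω whenever α and β are both upward loops at p for ω. By density, we may assume that the horizontal foliation of ω is minimal.

If α and β meet only at p and cross there, they span an edge and we are done.

Suppose they meet only at p, with α to the left of β. By minimality, there is a leftward horizontal segment from the left bank of α to the right bank of β, with interior disjoint from both. Follow the left bank of α from p, then this segment tilted slightly upward, then the right bank of β back to p. This gives an upward loop that crosses both α and β at p and meets them nowhere else. So s_α = s_β.

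In general, use the usual surgery. Follow α to its first intersection with β, and then follow β to p. After a small perturbation, this upward loop meets β only at p, and it meets α fewer times than β does. Induction finishes the argument.

So every covering of T°/ℂ\* is trivial, and each of its components is simply connected. The kernel of μ is the fundamental group of such a component. The image of μ is given by [CS, Theorem A]. ∎

**Proof of the Corollary.** Mapping class groups are residually finite, which gives (1). Orbifold fundamental groups of quasi-projective strata are finitely presented, which gives (2).

For (3), the framing is equivalent to the hyperelliptic one by [Ka]. So Mod_{g,1}[ξ] contains a hyperelliptic involution fixing the marked point. By the Theorem, this group acts on a component in 𝒯_{g,1} that is the orbifold universal cover.

If that cover were contractible, the involution would have a fixed point by Smith theory, a tool also used in [CHQY]. The fixed point would be a hyperelliptic curve with its zero at a Weierstrass point. Such a differential lies in the hyperelliptic component, a contradiction. ∎

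## References

- [Bo] C. Boissy, *Connected components of the strata of the moduli space of meromorphic differentials*, arXiv:1211.4951.
- [BS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).
- [CS] A. Calderon, N. Salter, *Framed mapping class groups and the monodromy of strata of Abelian differentials*, arXiv:2002.02472.
- [CHQY] D. Chen, J. Huang, Y. Qiu, F. Yu, *Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory*, arXiv:2612.02401.
- [Ch] D. Chéniot, *Une démonstration du théorème de Zariski sur les sections hyperplanes d'une hypersurface projective et du théorème de Van Kampen sur le groupe fondamental du complémentaire d'une courbe projective plane*, Compositio Math. 27 (1973).
- [DS] Q. De Mourgues, A. Sportiello, *A combinatorial approach to Rauzy-type dynamics I*, arXiv:1705.01641.
- [HKK] F. Haiden, L. Katzarkov, M. Kontsevich, *Flat surfaces and stability structures*, Publ. Math. IHÉS 126 (2017).
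- [HV] A. Hatcher, K. Vogtmann, *Tethers and homology stability for surfaces*, arXiv:1508.04334.
- [Ka] N. Kawazumi, *The mapping class group orbits in the framings of compact surfaces*, arXiv:1703.02258.
- [KQ] A. King, Y. Qiu, *Cluster exchange groupoids and framed quadratic differentials*, Invent. Math. 220 (2020).
- [KZ1] M. Kontsevich, A. Zorich, *Lyapunov exponents and Hodge theory*, arXiv:hep-th/9701164.
- [KZ2] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).
- [Pu] A. Putman, *Partial Torelli groups and homological stability*, arXiv:1901.06624.
- [Sa] N. Salter, *Fundamental groups of strata of abelian differentials of low codimension*, arXiv:2509.25357.
- [St] K. Strebel, *Quadratic Differentials*, Springer, 1984.
- [Wa] N. Wahl, *Homological stability for mapping class groups of surfaces*, arXiv:1006.4476.
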